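\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The isoperimetric problem for H-surfaces]{The isoperimetric problem for H-surfaces\\ of arbitrary topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 49Q20, 35J66}
\keywords{Prescribed mean curvature, Plateau's problem, isoperimetric inequality, spherical caps}

\begin{abstract}
We determine the least possible boundary length $L$ of a compact surface in $\R^3$ with given area $A$ and mean curvature bounded by $h$, with no restriction on its topology. The inequality $L^2\ge4\pi A-h^2A^2$, which is classical for disks, holds for all surfaces with $h^2A\le36\pi/25$, and spherical caps are the only extremals. Beyond this value it fails and is replaced by $L\ge4\sqrt{\pi A}-2hA$. This bound is again optimal, and it is approached by radial graphs over spheres with many small holes. We deduce sharp area estimates for solutions of Plateau's problem of any genus. We also prove that spherical caps are the extremals of small area in every dimension.
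\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size of the solutions of Plateau's problem for surfaces with prescribed mean curvature. Given a contour in $\R^3$ and a bound $|H|\le h$, we ask which areas a surface spanning the contour can have, and we look for the optimal answer in terms of the length of the contour. Existence and representation theorems, such as those of Caldiroli and Iacopetti \cite{CI} for $H$-surfaces in cones, usually concern disks which minimize an energy or are stable. Here we assume nothing about topology, orientability, embeddedness or stability.

Let us fix the setting. A \emph{surface} is a smooth immersion $X\colon\Sigma\to\R^3$ of a compact connected two-dimensional manifold, whose boundary may be empty or have any number of components. We write $A$ for its area, $L$ for the length of its boundary, and $H$ for the average of its principal curvatures. If $|H|\le h$, the Gaussian curvature is at most $h^2$. When $\Sigma$ is a disk, Bol's theorem \cite{Bol,BdC} therefore gives
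\begin{equation}\label{bol}
L^2\ge4\pi A-h^2A^2,
\end{equation}
with equality for the spherical caps of radius $1/h$. This argument is intrinsic and needs simple connectivity. To describe what happens in general, set
$$
\I_h(A):=\begin{cases}\sqrt{4\pi A-h^2A^2}&\text{if } h^2A\le\frac{36\pi}{25},\\[4pt]
4\sqrt{\pi A}-2hA&\text{if } h^2A\ge\frac{36\pi}{25}.\end{cases}
$$
Our main result is the following.

\begin{theorem}\label{thm:main}
For every surface in $\R^3$ and every $h>0$,
\begin{equation}\label{main}
L+2\int_\Sigma(|H|-h)_+\ \ge\ \I_h(A).
\end{equation}
In particular $L\ge\I_h(A)$ whenever $|H|\le h$. Equality holds in \eqref{main} if and only if $X$ is an embedding onto a spherical cap of radius $1/h$ with $h^2A\le36\pi/25$, or onto a round sphere with $36\pi/25\le h^2A\le4\pi$.
\end{theorem}

The second branch of $\I_h$ is optimal also under the pointwise bound on $H$. Thus the isoperimetric problem for surfaces of bounded mean curvature in $\R^3$ is solved for every value of the area.

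\begin{theorem}\label{thm:sharp}
Let $h>0$ and $0<h^2A<4\pi$. The infimum of $L$ among all surfaces with area $A$ and $|H|\le h$ equals $\I_h(A)$. If $h^2A>36\pi/25$, the infimum is not attained, and it is approached by radial graphs which converge to the round sphere of area $A$.
\end{theorem}

Hence \eqref{bol} is true for all topological types exactly up to the area $36\pi/(25h^2)$, which is smaller than that of the hemisphere. For the usual classes of small solutions of Plateau's problem, the restriction on the area can be dropped.

\begin{theorem}\label{thm:plateau}
Let $X$ be a surface with $|H|\le h$. Then \eqref{bol} holds in each of the following cases:
\begin{itemize}
\item[(i)] $X(\Sigma)$ lies in a closed ball of radius $3/(5h)$;
\item[(ii)] $H$ is constant and the surface is a cartesian graph;
\item[(iii)] $X=X_1$ for a smooth family of immersions $X_t\colon\Sigma\to\R^3$, $t\in[0,1]$, such that $X_0$ is minimal and $|H_t|\le h$, $hL_t<2\pi$ for all $t$.
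\end{itemize}
In case (iii) one has $h^2A\le2\pi-\sqrt{4\pi^2-h^2L^2}$. The radius in (i) cannot be increased.
\end{theorem}

Statement (ii) is false for radial graphs (Remark \ref{rem:und}). Statement (iii) is the sharp a priori area bound for the continuity method, and it does not depend on the genus.

The method also applies to hypersurfaces of $\R^{n+1}$, for which there is no intrinsic approach even in the case of a ball. We keep the letters $A$ and $L$ for the measures of $\Sigma$ and $\partial\Sigma$. Let $V(\theta)$ be the measure of a cap of angular radius $\theta$ in $\Sp^n$, and let $I(a)$ be the boundary measure of a cap of measure $a$.

\begin{theorem}\label{thm:higher}
Let $n\ge3$, $h>0$, and let $X\colon\Sigma\to\R^{n+1}$ be a smooth immersion of a compact connected $n$-manifold with $h^nA\le\frac25V\big(\frac{\pi}{2(n-1)}\big)$. Then
$$
L+n\int_\Sigma(|H|-h)_+\ \ge\ h^{1-n}I(h^nA),
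$$
with equality if and only if $X$ is an embedding onto a spherical cap of radius $1/h$.
\end{theorem}

We now compare these statements with earlier work. The isoperimetric inequality for minimal disks is due to Carleman \cite{Car}. Estimates for disk-type $H$-surfaces were obtained by Heinz \cite{He} and Kaul \cite{Kaul}, see also \cite{CvdM}, and L\'opez and Montiel \cite{LM} applied \eqref{bol} to disks of constant mean curvature. For arbitrary topology one has the inequality of Allard \cite{All} and of Michael and Simon \cite{MS}. Brendle \cite{Br} proved its sharp form in codimension at most two, and this was recently extended to varifolds \cite{San,Ts}. For surfaces in $\R^3$ it reads
\begin{equation}\label{brendle}
L+2\int_\Sigma|H|\ge2\sqrt{\pi A}.
\end{equation}
This is the limit of \eqref{main} as $h\to0$. Its only extremals are flat disks, and the bound $L\ge2\sqrt{\pi A}-2hA$ which it yields under $|H|\le h$ is void for $h^2A\ge\pi$. At the other end of the range, the case $L=0$ of Theorem \ref{thm:main} contains the classical fact that a closed surface with $|H|\le h$ has $h^2A\ge4\pi$; this is the simplest case of Almgren's principle \cite{Alm}. For \emph{closed embedded} surfaces, \eqref{main} also follows from the Minkowski inequality $\int|H|\ge2\sqrt{\pi A}$, recently proved in \cite{LL,Mink1,Mink2}. We do not use that result. To our knowledge, no inequality that is sharp on spherical caps was known for $H$-surfaces of general topological type.

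Let us outline the proof. We start from the contact set argument of Brendle \cite{Br}, which extends Cabr\'e's proof \cite{Cab} of the Euclidean isoperimetric inequality; see also \cite{Br2}. There one solves a linear Neumann problem and normalizes it by scaling. A bound on $H$ destroys scale invariance, so we solve instead the nonlinear problem
$$
\Delta u=n\sqrt{\beta^2+(1-|\nabla u|^2)_+}\ \text{ in }\Sigma,\qquad \partial_\nu u=1\ \text{ on }\partial\Sigma ,
$$
which is satisfied by a multiple of the height function on a cap of the unit sphere. The number $\beta$ is part of the unknown. For each $\beta$ we find an explicit weight on the unit ball for which the contact set argument loses nothing on the cap, and we obtain a tangent line to the isoperimetric profile of the sphere. The problem may, however, have no solution with $\beta$ in the range where the weight is positive. In that case we lower the reference curvature and treat the excess of $|H|$ as additional boundary. For $n=2$ this produces exactly the tangent lines to the second branch of $\I_h$.

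Some questions remain open. The surfaces which prove Theorem \ref{thm:sharp} have variable mean curvature and many boundary components. We do not know whether the second branch can be improved for constant $H$, or for a connected boundary. For $n\ge3$ we determine the profile only in the range of Theorem \ref{thm:higher}.

The paper is organized as follows. Sect.~2 fixes the notation and recalls two known tools. In Sect.~3 we introduce the weights and solve the Neumann problem. Theorems \ref{thm:main} and \ref{thm:higher} are proved in Sect.~4, and Theorem \ref{thm:sharp} in Sect.~5. Sect.~6 contains the proof of Theorem \ref{thm:plateau} and an application to surfaces bounded by a circle.

\section{Notation and preliminary results}

From now on $n\ge2$, and $X\colon\Sigma\to\R^{n+1}$ is a smooth immersion of a compact connected $n$-manifold. The operators $\nabla$, $D^2$, $\Delta$ refer to the induced metric, and tangent vectors are identified with their images under $dX$. We denote by $\nu$ the outer unit conormal. Boundary conditions are void if $\partial\Sigma=\varnothing$. For a local unit normal $N$ we put $W=dN$ and $H=\frac1n\operatorname{tr}W$, so that
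\begin{equation}\label{hess}
D^2(\xi\cdot X)=-(\xi\cdot N)\,W\qquad\text{for all }\xi\in\R^{n+1}.
\end{equation}
The function $|H|$ is globally defined. By a dilation we may and do assume $h=1$. We set
$$
E:=(|H|-1)_+,\qquad \PP:=L+n\int_\Sigma E,\qquad \I:=\I_1 .
$$

With $\omega=|\Sp^{n-1}|$ we have $V(\theta)=\omega\int_0^\theta\sin^{n-1}\vartheta\,d\vartheta$ and $I(V(\theta))=\omega\sin^{n-1}\theta$. Thus $I'(V(\theta))=(n-1)\cot\theta$, and $I$ is concave. Consequently, for $\theta\in(0,\frac\pi2]$ and $0\le a\le|\Sp^n|$,
\begin{equation}\label{tangent}
I(a)\le m(\theta)+(n-1)a\cot\theta,\qquad\text{where}\quad m(\theta):=\omega\sin^{n-1}\theta-(n-1)V(\theta)\cot\theta .
\end{equation}
For $n=2$ one has $I(a)=\sqrt{4\pi a-a^2}$ and $m(\frac\pi2)=2\pi$. If $a=4\pi R^2$ with $0<R\le1$, the two expressions defining $\I(a)$ are $4\pi R\sqrt{1-R^2}$ and $8\pi R(1-R)$. Comparing them, we get
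\begin{equation}\label{min}
\I(a)=\min\big\{I(a),\,4\sqrt{\pi a}-2a\big\}\qquad\text{for }0<a\le4\pi,
\end{equation}
and the two terms are equal only for $R=\frac35$ and $R=1$.

The first tool is the linear theory of the Neumann problem.

\begin{proposition}[see \cite{ADN,GT}]\label{prop:lin}
Let $f\in C^0(\Sigma)$ with $\int_\Sigma f=L$, and let $n<p<\infty$. There is a unique $u\in W^{2,p}(\Sigma)$ with zero mean such that $\Delta u=f$ in $\Sigma$ and $\partial_\nu u=1$ on $\partial\Sigma$. The affine map $f\mapsto u$ is continuous and $\|u\|_{W^{2,p}}\le C(1+\|f\|_\infty)$. If $f$ is H\"older continuous, then $u\in C^2(\Sigma)$, up to the boundary.
\end{proposition}

The second tool is the contact set inequality. We include its short proof.

\begin{proposition}[see \cite{Br}]\label{prop:abp}
Let $u\in C^2(\Sigma)$ with $\partial_\nu u=1$ on $\partial\Sigma$, and put $v:=(1-|\nabla u|^2)_+$. Let $J(x,t)$ be the product of the positive parts of the eigenvalues of $D^2u(x)+tW(x)$, and let $\widehat J(x,t):=J(x,t)+J(x,-t)$. Then $\widehat J$ is continuous and independent of the choice of $N$,
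\begin{equation}\label{amgm}
J(x,t)\le\big(\tfrac1n\Delta u+tH\big)_+^n ,
\end{equation}
and for every Borel function $\rho\colon(0,1]\to[0,\infty)$ we have
\begin{equation}\label{abp}
\int_{|\xi|<1}\rho(1-|\xi|^2)\,d\xi\le\int_{\{v>0\}}\int_0^{\sqrt v}\rho(v-t^2)\,\widehat J(x,t)\,dt\,dx .
\end{equation}
\end{proposition}

\begin{proof}
The first assertions are clear, and \eqref{amgm} is the inequality between the geometric and the arithmetic mean. On the normal bundle consider the $C^1$ map $\Phi(x,tN)=\nabla u(x)+tN$. Its Jacobian is $\det(D^2u+tW)$, and $|\Phi|^2=|\nabla u|^2+t^2$.

If $|\xi|<1$, then $\partial_\nu(u-\xi\cdot X)>0$ on $\partial\Sigma$, so $u-\xi\cdot X$ attains its minimum at an interior point $x$. There $\xi=\Phi(x,tN)$ with $t=\xi\cdot N$, and $D^2u+tW\ge0$ by \eqref{hess}. Hence the unit ball is covered by the image of the set where $t^2<v$ and $D^2u+tW\ge0$. On this set the Jacobian equals $J$, and \eqref{abp} follows from the area formula.
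\end{proof}

\section{A family of weights and a nonlinear Neumann problem}

In this section we construct the two objects to which Proposition \ref{prop:abp} will be applied. Set
$$
\theta_n:=\frac{\pi}{2(n-1)},\qquad \beta_n:=\cot\theta_n ,
$$
so that $\beta_2=0$ and $\beta_n\ge1$ for $n\ge3$. For $\beta>0$ and $w\in(0,1]$ define
$$
\rho_\beta(w):=\frac{1}{\pi\sqrt w}\,\operatorname{Re}\,\big(\beta+i\sqrt w\big)^{1-n}.
$$
This weight is designed to satisfy \eqref{fibre} below, which is an Abel-type equation of the kind inverted by Cormack \cite{Cor}.

\begin{lemma}\label{lem:weight}
Let $\beta=\cot\theta$ with $\theta\in(0,\frac\pi2)$.
\begin{itemize}
\item[(i)] If $\beta\ge\beta_n$, then $\rho_\beta>0$ on $(0,1)$ and $\rho_\beta(1)\ge0$.
\item[(ii)] If $v\in(0,1]$ and $y=\sqrt{\beta^2+v}$, then
\begin{equation}\label{fibre}
\int_{-\sqrt v}^{\sqrt v}\rho_\beta(v-t^2)\,(y+t)^n\,dt=ny-(n-1)\beta .
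\end{equation}
\item[(iii)] $\int_{|\xi|<1}\rho_\beta(1-|\xi|^2)\,d\xi=m(\theta)$, and $m(\theta)\ge\beta V(\theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $w<1$ the argument of $\beta+i\sqrt w$ lies in $(0,\theta)$, and $(n-1)\theta\le\frac\pi2$.

(ii) Put $q=\sqrt v$ and $t=q\cos\psi$. The integral becomes
$$
\frac1{2\pi}\int_{-\pi}^{\pi}(y+q\cos\psi)\Big(\frac{y+q\cos\psi}{\beta+iq\sin\psi}\Big)^{n-1}d\psi .
$$
Let $z=e^{-i\psi}$ and $\mu=\frac{y-\beta}{q}=\frac{q}{y+\beta}\in(0,1)$. Then
$$
(y+q\cos\psi)(1-\mu z)-(\beta+iq\sin\psi)(1+\mu z)=y-\beta+qz-\mu z\,(y+\beta+qz^{-1})=0 .
$$
Therefore the integrand equals
$$
\Big(y+\frac q2(z+z^{-1})\Big)\Big(\frac{1+\mu z}{1-\mu z}\Big)^{n-1}
=\Big(y+\frac q2(z+z^{-1})\Big)\big(1+2(n-1)\mu z+\cdots\big),
$$
where the dots stand for higher powers of $z$. Its mean value is $y+(n-1)\mu q=ny-(n-1)\beta$.

(iii) Use polar coordinates centred at a point $p$ with $|p|=1/\sin\theta$. Consider a ray making an angle $\vartheta$ with $-p$, and put $y=\cos\vartheta/\sin\theta$. At distance $y+t$ from $p$ on this ray we have $1-|\xi|^2=y^2-\beta^2-t^2$. The ray meets the ball if and only if $y>\beta$, that is, $\vartheta<\theta$. By (ii), the integral equals
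$$
\omega\int_0^\theta\Big(n\frac{\cos\vartheta}{\sin\theta}-(n-1)\beta\Big)\sin^{n-1}\vartheta\,d\vartheta=m(\theta).
$$
The bracket is at least $\beta$, which gives the last assertion.
\end{proof}

We now join two families of nonlinearities into a single monotone one. For $s\ge0$ and $r\ge0$ let
$$
k(s):=\min\{s,1\},\qquad\beta(s):=\beta_n+(s-1)_+,
$$
$$
f_s(r):=n\Big(k(s)\sqrt{\beta(s)^2+(1-r^2)_+}-1+k(s)\Big).
$$
The function $f_s(r)$ is continuous in $(s,r)$, H\"older continuous in $r$, and strictly increasing in $s$. It is bounded for bounded $s$. Moreover $f_0\equiv-n$ and $f_s\ge n(s-1)$.

\begin{proposition}\label{prop:pde}
There exist $s>0$ and $u\in C^2(\Sigma)$ such that
\begin{equation}\label{pde}
\Delta u=f_s(|\nabla u|)-nE\ \text{ in }\Sigma,\qquad\partial_\nu u=1\ \text{ on }\partial\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
Let $w\in C^1(\Sigma)$. By the properties just listed, there is a unique $s(w)$ with
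$$
\int_\Sigma f_{s(w)}(|\nabla w|)=\PP,
$$
and $0<s(w)\le1+\PP/(nA)$. Uniqueness and this bound imply that $s(w)$ depends continuously on $w$.

The function $f_{s(w)}(|\nabla w|)-nE$ has integral $L$ and is bounded independently of $w$. Let $T(w)$ be the corresponding solution in Proposition \ref{prop:lin}. Then $T\colon C^1(\Sigma)\to C^1(\Sigma)$ is continuous, and its range is bounded in $W^{2,p}$, hence relatively compact in $C^1$. By Schauder's theorem $T$ has a fixed point $u$. Since $\nabla u$ is H\"older continuous and $E$ is Lipschitz, the right-hand side of \eqref{pde} is H\"older continuous, and so $u\in C^2(\Sigma)$.
\end{proof}

\section{The isoperimetric inequality and its equality cases}

In this section we prove Theorems \ref{thm:main} and \ref{thm:higher}. We fix a solution $(u,s)$ of \eqref{pde} and write $k=k(s)$ and $\beta=\beta(s)=\cot\theta$, with $\theta\in(0,\theta_n]$. With $v$ and $\widehat J$ as in Proposition \ref{prop:abp}, we also put
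$$
y:=\sqrt{\beta^2+v},\qquad e:=1-k+E\ge0 .
$$
By \eqref{pde} and the divergence theorem,
\begin{equation}\label{basic}
\tfrac1n\Delta u=ky-e,\qquad |H|\le k+e,\qquad nk\int_\Sigma y=\PP+n(1-k)A .
\end{equation}

\begin{proposition}\label{prop:key}
We have
\begin{equation}\label{key}
\PP\ge k^{1-n}m(\theta)+(n-1)k\beta A-n(1-k)A .
\end{equation}
\end{proposition}

\begin{proof}
We argue in three steps.

\smallskip\noindent\textbf{Step 1:} a pointwise bound. For any $a\in\R$, the function $\sigma\mapsto(a+\sigma)_+^n+(a-\sigma)_+^n$ is even and convex, hence nondecreasing for $\sigma\ge0$. Let $0\le t\le\sqrt v$, so that $t\le1$ and $t\le y$. By \eqref{amgm} and \eqref{basic},
\begin{equation}\label{chain}
\begin{aligned}
\widehat J(x,t)&\le\big(ky-e+t|H|\big)_+^n+\big(ky-e-t|H|\big)_+^n\\
&\le\big(k(y+t)-e(1-t)\big)_+^n+\big(k(y-t)-e(1+t)\big)_+^n\\
&\le k^n\big[(y+t)^n+(y-t)^n\big].
\end{aligned}
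\end{equation}

\smallskip\noindent\textbf{Step 2:} the case $\beta>0$. Since $\beta\ge\beta_n$, we can take $\rho=\rho_\beta$ in \eqref{abp}. By Lemma \ref{lem:weight} and \eqref{chain},
\begin{equation}\label{int1}
m(\theta)\le k^n\int_{\{v>0\}}\big(ny-(n-1)\beta\big)\le k^n\int_\Sigma\big(ny-(n-1)\beta\big).
\end{equation}
The second inequality holds because the integrand equals $\beta$ where $v=0$. Now \eqref{key} follows from the last identity in \eqref{basic}.

\smallskip\noindent\textbf{Step 3:} the case $\beta=0$. Here $n=2$ and $y=\sqrt v$. For $0<\varepsilon\le1$ we use \eqref{abp} with
$$
\rho_\varepsilon(w)=\frac{\varepsilon}{\pi\sqrt w\,(\varepsilon^2+w)} .
$$
As $\varepsilon\to0$, the left-hand side tends to $m(\frac\pi2)=2\pi$. For fixed $v>0$, the measure $\rho_\varepsilon(v-t^2)\,dt$ on $(0,\sqrt v)$ has mass
$$
\frac1\pi\int_0^{\pi/2}\frac{\varepsilon\,d\psi}{\varepsilon^2+v\sin^2\psi}=\frac1{2\sqrt{\varepsilon^2+v}},
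$$
and it concentrates at $t=\sqrt v$. So the inner integral in \eqref{abp} tends to $\widehat J(x,\sqrt v)/(2\sqrt v)$. The last line of \eqref{chain} increases if $y$ is replaced by $\sqrt{\varepsilon^2+v}$. Hence, by \eqref{fibre}, the inner integral is at most $2\sqrt{\varepsilon^2+v}-\varepsilon\le3$. Dominated convergence and \eqref{chain} give
\begin{equation}\label{int2}
2\pi\le\int_{\{v>0\}}\frac{\widehat J(x,\sqrt v)}{2\sqrt v}\le2k^2\int_\Sigma\sqrt v=k\big(\PP+2(1-k)A\big),
\end{equation}
which is \eqref{key}.
\end{proof}

\begin{proposition}\label{prop:eq}
Assume that equality holds in \eqref{key}.
\begin{itemize}
\item[(i)] If $k=1$ and $\beta>0$, then $X$ is an embedding onto a cap of a unit sphere.
\item[(ii)] If $k<1$ and $\beta=0$, then $X$ is an embedding onto a round sphere.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Both inequalities in \eqref{int1} are equalities. Hence $\{v=0\}$ has measure zero. Moreover, by continuity and Lemma \ref{lem:weight}(i), equality holds throughout \eqref{chain} whenever $0<t<\sqrt v$.

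Letting $t\to0$ we get $J(x,0)=y^n$. By \eqref{amgm} and its equality case, $e=0$ and $D^2u=y\,\Id$ on $\{v>0\}$. For $t>0$, equality in the second line of \eqref{chain} forces $|H|=1$, and equality in the first line forces $W=H\,\Id$. By density, these relations and the bound $|\nabla u|\le1$ hold on all of $\Sigma$.

Choose the normal for which $W=\Id$. Then $X-N$ is constant, and after a translation $X=N$ is a local isometry into $\Sp^n$. Differentiating $y^2=\beta^2+1-|\nabla u|^2$ gives $\nabla y=-\nabla u$. The $\R^{n+1}$-valued function $p:=yX-\nabla u$ is constant, since for every tangent vector $\tau$
$$
dp(\tau)=-(\tau\cdot\nabla u)X+y\tau-\big(y\tau-(\tau\cdot\nabla u)X\big)=0 .
$$
Thus $p\cdot X=y\ge\beta$ and $|p|^2=1+\beta^2$. So $X$ takes values in the cap $D=\{x\in\Sp^n: p\cdot x\ge\beta\}$.

On $\partial\Sigma$ we have $|\nabla u|=1$, whence $X(\partial\Sigma)\subset\partial D$. Interior points are mapped to interior points, because $X$ is open there. Therefore $X\colon\Sigma\to D$ is a covering map. As $D$ is simply connected, $X$ is a diffeomorphism.

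(ii) Now $n=2$ and $e>0$. Equality in \eqref{int2} shows that the open set $\{v>0\}$ is nonempty and that $\widehat J(x,t)=(2kt)^2$ on it, where $t=\sqrt v=y$. On the other hand, the second line of \eqref{chain} gives
$$
\widehat J(x,t)\le\big(2kt-e(1-t)\big)_+^2 .
$$
So $v=1$ wherever $v>0$, and by connectedness $v\equiv1$. Hence $u$ is constant and $\partial\Sigma=\varnothing$. By \eqref{basic}, $e=k$ and $|H|\le2k$. The identity $\widehat J(x,1)=4k^2$ now says that $\det W=4k^2\ge H^2$. Thus the surface is totally umbilical, and $X$ is a covering of a round sphere, hence an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n=2$. If $A>4\pi$, then $\I(A)<0$ and \eqref{main} is strict. So assume $A\le4\pi$.

If $\beta>0$, then $k=1$. By \eqref{key}, \eqref{tangent} and \eqref{min},
$$
\PP\ge m(\theta)+\beta A\ge I(A)\ge\I(A).
$$
If $\beta=0$, then by \eqref{key} and \eqref{min},
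$$
\PP\ge\frac{2\pi}k+2kA-2A\ge4\sqrt{\pi A}-2A\ge\I(A).
$$
This proves \eqref{main}.

Suppose that $\PP=\I(A)$. In the first case Proposition \ref{prop:eq}(i) applies, and $I(A)=\I(A)$ forces the cap to have area at most $36\pi/25$. In the second case $A\ge36\pi/25$ and $k=\sqrt{\pi/A}\le\frac56$, so Proposition \ref{prop:eq}(ii) applies. Conversely, a cap of the unit sphere has $\PP=I(A)$, and a sphere of radius $R\le1$ has $\PP=8\pi R(1-R)=4\sqrt{\pi A}-2A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $n\ge3$, so that $\beta\ge\beta_n\ge1$. If $k=1$, then $\PP\ge I(A)$ by \eqref{key} and \eqref{tangent}, and equality implies that the hypersurface is a cap, by Proposition \ref{prop:eq}(i).

If $k<1$, then $\beta=\beta_n$, and \eqref{key} reads $\PP\ge g(k)$, where
$$
g(\kappa):=\kappa^{1-n}m(\theta_n)+\big(n+(n-1)\beta_n\big)\kappa A-nA .
$$
Since $2n\le3(n-1)\beta_n$, the assumption on $A$ and Lemma \ref{lem:weight}(iii) give
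$$
\big(n+(n-1)\beta_n\big)A\le(n-1)\beta_nV(\theta_n)\le(n-1)m(\theta_n).
$$
So $g'<0$ on $(0,1)$, and $\PP>g(1)\ge I(A)$ by \eqref{tangent}. Finally, caps of the unit sphere clearly give equality.
\end{proof}

\begin{remark}
Both sides of \eqref{main} are continuous under $C^2$ convergence, so the inequality holds for $C^2$ immersions. By removing small neighbourhoods of the branch points, it extends to $H$-surfaces with bounded $H$ which are $C^2$ up to the boundary and have finitely many branch points. It also holds for disconnected surfaces, because $\I_h$ is concave and vanishes at $0$.
\end{remark}

\section{Perforated spheres and optimality of the second branch}

A sphere of radius $R<1$ has too much mean curvature, and \eqref{main} charges the excess at the same rate as boundary length. In this section we turn the excess into actual boundary, by pulling the sphere outwards with many small catenoidal necks. Necks of this kind are familiar from gluing constructions such as \cite{Kap}. Since we only need an inequality for $H$, no nonlinear equation has to be solved.

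\begin{proposition}\label{prop:perf}
Let $0<R<1$ and $\varepsilon>0$. There is a surface in $\R^3$ with $|H|\le1$, which is a radial graph over a sphere with finitely many disks removed, such that
$$
\big||X|-R\big|\le\varepsilon,\qquad|A-4\pi R^2|\le\varepsilon,\qquad|L-8\pi R(1-R)|\le\varepsilon .
$$
\end{proposition}

\begin{proof}
Let $\Sp_R$ be the sphere of radius $R$ centred at the origin. Fix $\delta\in(0,\frac14)$ and put $c:=\frac2R-2+4\delta$. We shall choose a large number $M$, then a small number $\sigma$, and finally let a length $d$ tend to $0$. All estimates are uniform in $d$ and in the index $i$. We divide the construction into five steps.

\smallskip\noindent\textbf{Step 1:} a function with logarithmic poles. Let $\{p_i\}$ be a maximal subset of $\Sp_R$ with mutual geodesic distances at least $d$, and let $a_i$ be the areas of its Voronoi cells. The cell of $p_i$ lies between the geodesic disks $B_{d/2}(p_i)$ and $\overline{B_d(p_i)}$, so $a_i$ is comparable to $d^2$.

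Take a smooth function $\chi\ge0$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. Set
$$
b(x,p):=\gamma\,\chi\big(\dist(x,p)/(Md)\big),
$$
with $\gamma$ chosen so that $\int_{\Sp_R}b(x,p)\,dp=1$. Then $|\nabla_pb|\le C(Md)^{-3}$, and comparing the integral with its Riemann sum gives
$$
\Big|\sum_ia_ib(x,p_i)-1\Big|\le\frac CM ,
$$
with $C$ independent of $M$ as long as $Md\le R$. We fix $M$ so large that $cC/M\le\delta$.

Let $G_i$ be the function of $r=\dist(\cdot,p_i)$ which vanishes for $r\ge Md$ and satisfies
$$
-|\partial B_r(p_i)|\,G_i'(r)=1-\int_{B_r(p_i)}b(\cdot,p_i).
$$
Then $\Delta G_i=b(\cdot,p_i)$ away from $p_i$. On $B_d(p_i)$ the function $G_i+\frac1{2\pi}\log(r/d)$ is smooth, with $j$-th derivatives of order $d^{-j}$. Put
$$
\phi:=c\sum_ia_iG_i,\qquad\tau_i:=\frac{ca_i}{2\pi}.
$$
Away from the poles we have $|\Delta\phi-c|\le\delta$, and so
\begin{equation}\label{lap}
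0<\tfrac2R-\Delta\phi\le2-3\delta .
\end{equation}
A bounded number of the $G_i$ are nonzero at each point. Hence $|\nabla^j\phi|\le C_\sigma d^{2-j}$ for $0\le j\le3$ at distance at least $\sigma d/2$ from the poles. On that region the radial graph $\Sigma_d=\{(1+\phi(x)/R)\,x\}$ has mean curvature
$$
2H=\tfrac2R-\Delta\phi+O(d).
$$

\smallskip\noindent\textbf{Step 2:} the shape of $\Sigma_d$ near a pole. Use cartesian coordinates $(x',x_3)$ with origin at $p_i$ and with the $x_3$-axis along the outer normal. We write graphs in the form $x_3=d^2Z(\xi)$, with $\xi=x'/d$. If $Z$ stays bounded in $C^2$, such a graph has $2H=-\Delta Z+O(d^2)$.

On $B_{d/2}(p_i)$ write $\phi=-\tau_i\log(r/d)+\phi_i$. For $|\xi|\le\frac12$ set
$$
q(\xi):=d^{-2}\phi_i\big(\exp_{p_i}(d\xi)\big)-\frac{|\xi|^2}{2R},\qquad t_i:=\frac{\tau_i}{d^2}.
$$
The numbers $t_i$ and the $C^2$ norm of $q$ are bounded, independently of $\sigma$. By \eqref{lap}, $|\Delta q|\le2-3\delta+O(d^2)$. Over the annulus $\sigma\le|\xi|\le\frac14$, the surface $\Sigma_d$ is the graph given by
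$$
Z=-t_i\log|\xi|+q(\xi)+o(1)\quad\text{in }C^2 .
$$

\smallskip\noindent\textbf{Step 3:} flattening the regular part. Let $\ell$ be the first order Taylor polynomial of $q$ at $0$. Take a logarithmic cut-off function $0\le\zeta\le1$ with $\zeta=0$ for $|\xi|\le2\sigma$, $\zeta=1$ for $|\xi|\ge\frac18$, and
$$
|\xi||\nabla\zeta|+|\xi|^2|D^2\zeta|\le C/|\log\sigma| .
$$
Define
$$
Z_1:=-t_i\log|\xi|+\ell+\zeta\,(q-\ell).
$$
Since $|q-\ell|\le C|\xi|^2$ and $|\nabla(q-\ell)|\le C|\xi|$, we have $|\Delta Z_1|\le|\Delta q|+C/|\log\sigma|$ for $\xi\ne0$. We fix $\sigma$ so small that $|\Delta Z_1|\le2-2\delta$ for all small $d$.

\smallskip\noindent\textbf{Step 4:} inserting the necks. Consider the piece of catenoid
$$
x_3=-\tau_i\operatorname{arccosh}\big(|x'|/\tau_i\big)+\tau_i\log(2d/\tau_i),\qquad|x'|\ge(1+\delta)\tau_i .
$$
Where $|x'|$ is comparable to $d$, it is given by $Z=-t_i\log|\xi|+O(d^2)$ in $C^2$. Rotate it by an angle $O(d)$ about a horizontal axis through $p_i$, and translate it vertically, so that the plane $x_3=0$ goes to the plane $x_3=d^2\ell(x'/d)$. The resulting minimal surface is given over $\sigma\le|\xi|\le2\sigma$ by
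$$
Z=-t_i\log|\xi|+\ell+o(1)=Z_1+o(1)\quad\text{in }C^2 .
$$

Near each $p_i$ we now use this catenoid for $|\xi|\le\sigma$, the graph given by $Z_1$ for $2\sigma\le|\xi|\le\frac18$, and $\Sigma_d$ for $|\xi|\ge\frac14$. On the two intermediate annuli we interpolate with fixed cut-off functions; the functions being joined differ there by $o(1)$ in $C^2$. The modified regions are pairwise disjoint. We obtain a smooth compact surface with $2|H|\le2-2\delta+o(1)$.

\smallskip\noindent\textbf{Step 5:} length and area. The boundary consists of circles of radii $(1+\delta)\tau_i$, so
$$
L=(1+\delta)\,c\sum_ia_i=(1+\delta)\big(8\pi R(1-R)+16\pi R^2\delta\big).
$$
The surface lies within distance $O(d^2|\log d|)$ of $\Sp_R$. Outside the catenoidal pieces its slope over $\Sp_R$ is $O(d)$, and each catenoidal piece has area $\pi\sigma^2d^2(1+o(1))$. Hence $A\to4\pi R^2$ as $d\to0$.

Finally, near $p_i$ the surface is a cartesian graph with Lipschitz constant bounded in terms of $\delta$, while the rays from the centre of $\Sp_R$ make an angle $O(d)$ with the $x_3$-axis. So the surface is a radial graph. It remains to take $\delta$ small and then $d$ small.
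\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Theorem \ref{thm:main} the infimum is at least $\I(A)$. It is attained by a cap if $A\le36\pi/25$, and the value $\I(A)$ is not attained if $36\pi/25<A<4\pi$.

In the latter case write $A=4\pi R^2$. Applying Proposition \ref{prop:perf} with radii $R_j\uparrow R$, we get radial graphs with $|H|\le1$, areas $A_j\le A$, $A_j\to A$, and $L_j\to8\pi R(1-R)=\I(A)$. Dilation by the factor $\sqrt{A/A_j}\ge1$ preserves the bound on $H$ and makes the area equal to $A$.
\end{proof}

\begin{remark}\label{rem:und}
Inequality \eqref{bol} already fails for annuli of constant mean curvature. Consider the unduloid with $H=1$ and neck radius $a$. The piece between two consecutive necks is a radial graph about its centre, with $L=4\pi a$ and
$$
A=4\pi\int_0^{\pi/2}\sqrt{a^2\cos^2\psi+(1-a)^2\sin^2\psi}\;d\psi=4\pi(1-a)+o(a)\qquad\text{as }a\to0 .
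$$
Thus $L/\I(A)\to1$, whereas $\sqrt{4\pi A-A^2}$ is of order $\sqrt a$.
\end{remark}

\section{Area estimates for solutions of Plateau's problem}

In this section $n=2$ and $|H|\le1$, so that $E=0$ and $\PP=L$. Since $m(\theta)=2\pi(\sqrt{1+\beta^2}-\beta)$, Proposition \ref{prop:key} says that for every solution $(u,s)$ of \eqref{pde}
\begin{align}
L&\ge2\pi\sqrt{1+\beta^2}+\beta(A-2\pi)&&\text{if }s=1+\beta\ge1,\label{good}\\
L&\ge\frac{2\pi}{s}-2(1-s)A&&\text{if }s\le1.\label{bad}
\end{align}
By \eqref{tangent}, inequality \eqref{good} implies \eqref{bol}. The following comparison principle helps to decide which case occurs.

\begin{lemma}\label{lem:comp}
Let $(u,s)$ solve \eqref{pde}. If $w\in C^2(\Sigma)$ and $\sigma>0$ satisfy $\Delta w\ge f_\sigma(|\nabla w|)$ in $\Sigma$ and $\partial_\nu w\le1$ on $\partial\Sigma$, then $s\ge\sigma$. In particular, $s$ is uniquely determined by the surface.
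\end{lemma}

\begin{proof}
For $0<\lambda<1$, the function $u-\lambda w$ attains its minimum at an interior point. There $\nabla u=\lambda\nabla w$ and
$$
f_s(\lambda|\nabla w|)=\Delta u\ge\lambda f_\sigma(|\nabla w|).
$$
Letting $\lambda\to1$ along a suitable sequence, we find $r\ge0$ with $f_s(r)\ge f_\sigma(r)$. Strict monotonicity gives $s\ge\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
(i) Suppose that $|X|\le\frac35$. Integrating $\frac12\Delta|X|^2=2-2H\,X\cdot N$, we get $2A\le\frac35(L+2A)$, that is, $L\ge\frac43A$. If $A\ge36\pi/25$, then $4\pi A\le\frac{25}9A^2\le L^2+A^2$. Otherwise \eqref{bol} follows from Theorem \ref{thm:main}.

For $R\in(\frac35,1)$ and small $\varepsilon$, the surfaces of Proposition \ref{prop:perf} violate \eqref{bol}. So the radius $\frac35$ is optimal.

(ii) If $H=0$, use \eqref{brendle}. Otherwise it is enough to prove \eqref{bol} with $h=|H|$, and we may assume $H=1$. There is a constant unit vector $e_0$ with $N\cdot e_0\ge0$. The function $w=-e_0\cdot X$ satisfies $\partial_\nu w\le1$ and
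$$
\Delta w=2N\cdot e_0=2\sqrt{1-|\nabla w|^2}=f_1(|\nabla w|).
$$
By Lemma \ref{lem:comp} we have $s\ge1$, and \eqref{good} applies.

(iii) Let $(u_t,s_t)$ solve \eqref{pde} for $X_t$, with $u_t$ of zero mean. The numbers $s_t$ are bounded, and the functions $u_t$ are bounded in $W^{2,p}$. If $t_j\to t$, every limit point of $(u_{t_j},s_{t_j})$ therefore solves \eqref{pde} for $X_t$. By the uniqueness in Lemma \ref{lem:comp}, $s_t$ is continuous in $t$.

By \eqref{bad}, $s_t=1$ would imply $L_t\ge2\pi$, so this value is never taken. By \eqref{brendle} we have $A_0<\pi$. If $s_0\le1$, then \eqref{bad} gives $L_0\ge2\pi(s_0^{-1}+s_0-1)\ge2\pi$, a contradiction. Hence $s_t>1$ for all $t$, and \eqref{good} holds for $X$ with $\beta>0$. It implies \eqref{bol} and, as $L<2\pi$, also $A<2\pi$. Together these give $A\le2\pi-\sqrt{4\pi^2-L^2}$.
\end{proof}

Without any smallness assumption, the area of a solution still has to avoid an explicit interval.

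\begin{corollary}\label{cor:gap}
If $|H|\le1$ and $L<48\pi/25$, then
$$
A\le2\pi-\sqrt{4\pi^2-L^2}\qquad\text{or}\qquad A\ge\pi\Big(1+\sqrt{1-\tfrac{L}{2\pi}}\Big)^2 .
$$
\end{corollary}

\begin{proof}
The function $\I$ increases up to $36\pi/25$, where it equals $48\pi/25$, and decreases afterwards. The two bounds are the two solutions of $\I(a)=L$.
\end{proof}

We close with the case of a circular contour (see \cite{Lo} for a survey). L\'opez and Montiel \cite{LM} deduced from \eqref{bol} that disks of constant mean curvature and small area spanning a circle are caps. For disks the restriction on the area was recently removed \cite{Esp,MN}. In higher genus some restriction is necessary, by the examples of Kapouleas \cite{Kap}.

\begin{corollary}
Let $X$ be a surface of any genus with $H\equiv1$, which maps $\partial\Sigma$ diffeomorphically onto a circle of radius $r<\frac{24}{25}$. If $A<\pi(1+\sqrt{1-r})^2$, then $X$ is an embedding onto a spherical cap smaller than a hemisphere.
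\end{corollary}

\begin{proof}
By Corollary \ref{cor:gap}, $A\le2\pi(1-\sqrt{1-r^2})$. It suffices to prove the opposite inequality, since then $L=\I(A)$ and the equality case of Theorem \ref{thm:main} applies.

Write the circle as $\vartheta\mapsto r\,\mathbf e(\vartheta)$, with $\mathbf e=(\cos\vartheta,\sin\vartheta,0)$, and write $\nu=\cos\gamma\,\mathbf e-\sin\gamma\,e_3$. Integrating $\Delta X=-2N$ gives $\int_{\partial\Sigma}\nu=\pm2\pi r^2e_3$. So the mean value of $\sin\gamma$ is $\pm r$, and the mean value of $\cos\gamma$ is at most $\sqrt{1-r^2}$.

Let $\xi=\cos\alpha\,\mathbf e(\vartheta)+\sin\alpha\,e_3$ with $|\alpha|<\frac\pi2$. The maximum of $\xi\cdot X$ on $\partial\Sigma$ is attained at the point with parameter $\vartheta$. If $\xi\cdot\nu=\cos(\alpha+\gamma(\vartheta))<0$, the maximum on $\Sigma$ is attained at an interior point. There $N=\xi$ and $0\le\det W\le1$, by \eqref{hess}. Hence the set of these directions has measure at most $A$. Its measure is
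$$
\int_0^{2\pi}\!\!\int_{\{\cos(\alpha+\gamma)<0\}}\cos\alpha\,d\alpha\,d\vartheta=\int_0^{2\pi}(1-\cos\gamma)\,d\vartheta\ge2\pi\big(1-\sqrt{1-r^2}\big).\qedhere
$$
\end{proof}

\end{document}
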